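# The optimal transport allocation has optimal tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge3$, exactly one equivariant allocation of Lebesgue measure to the Poisson point process minimizes the mean squared distance. We prove that the radius of its cells has tail $\exp(-(\kappa_d+o(1))R^d)$. No allocation can improve on the order $R^d$. Since this allocation is the limit of a process that equalizes pressures, this answers a question of Markó and Timár. The number $\kappa_d$ is the best constant in a new inequality, which bounds the largest displacement of a monotone map by a relative entropy. We also find the exact asymptotics of the uniform error of the empirical optimal transport map between smooth densities on the torus, in every dimension $d\ge2$.

## 1. Introduction

Let $\omega$ be the Poisson point process of intensity 1 in $\mathbb R^d$, $d\ge3$, and call its points *centers*. Among the equivariant ways of giving each center a cell of volume 1, exactly one minimizes the mean squared distance from a point to its center [HS]. We call it the *Brenier allocation*. Its cells are convex polytopes.

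Write $T(x)$ for the center that receives $x$. Under the Palm measure $\mathbf P'$, write $C_0$ for the cell of the origin and $\operatorname{rad}C_0=\sup_{x\in C_0}|x|$. Define
$$
\kappa_d=\inf\Big\{-\int_{\mathbb R^d}\log\det(I+D^2u)\,dx:\ u\in C_c^\infty,\ I+D^2u>0,\ \max|\nabla u|=1\Big\}.\tag{1.1}
$$

**Theorem 1.1.** *For $d\ge3$ we have $0<\kappa_d<|B_1|$, and the Brenier allocation satisfies*
$$
\lim_{R\to\infty}R^{-d}\log\mathbf P'[\operatorname{rad}C_0>R]=\lim_{R\to\infty}R^{-d}\log\mathbf P[|T(0)|>R]=-\kappa_d .
$$
*In particular, $\mathbf P'[\operatorname{diam}(\{0\}\cup C_0)>R]\le Ce^{-cR^d}$.*

The constant comes from a deterministic inequality. Put $h(t)=t\log t-t+1$. For a locally finite measure $\rho$, let $H(\rho)=\int h(\rho(y))\,dy$ if $\rho$ has a density, and $H(\rho)=\infty$ otherwise.

**Theorem 1.2.** *Let $d\ge3$, and let $\psi$ be convex on $\mathbb R^d$. Suppose that $\nabla\psi(x)-x$ is $O(|x|^{1/4})$ at infinity and that its average over $B_s$ tends to $0$ as $s\to\infty$. If $\rho$ is the image of Lebesgue measure under $\nabla\psi$, then*
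$$
\kappa_d\,\|\nabla\psi-\mathrm{id}\|_\infty^d\le H(\rho).
$$
*The constant is the best possible.*

The third result concerns finitely many points. Let $f,g$ be smooth positive probability densities on $\mathbb R^d/\mathbb Z^d$, and let $g_n$ be the empirical measure of $n$ independent samples $Y_i$ from $g$. Let $T$ and $T_n$ be the optimal maps, for the squared distance, from $f$ to $g$ and from $f$ to $g_n$. They lift to gradients of convex functions $\psi,\psi_n$ that differ from $|x|^2/2$ by periodic functions. Moreover, $\psi$ is smooth and $\det D^2\psi=f/(g\circ T)$ [CE]. With $\|\cdot\|$ the operator norm, put
$$
\Lambda=\max_x\ \|D^2\psi(x)\|^{1/2}\,\big(f(x)\,g(Tx)\big)^{-1/(2d)} .
$$

**Theorem 1.3.** *As $n\to\infty$, in probability,*
$$
\|T_n-T\|_\infty=(\Lambda+o(1))\cdot\begin{cases}\Big(\dfrac{\log n}{\kappa_d\,n}\Big)^{1/d},& d\ge3,\\[3mm] \dfrac{\log n}{2\sqrt{\pi n}},& d=2.\end{cases}
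$$

For uniform densities $\Lambda=1$, and the theorem gives the longest distance travelled in the quadratic optimal transport to $n$ random points. For $d\ge3$ this is within a constant factor of the minimax distance found by Shor and Yukich [SY]. For $d=2$ it exceeds the minimax distance of Leighton and Shor [LS] by a factor of order $(\log n)^{1/4}$.

Informally, one may think of a gas released at every center. Each portion expands and pushes its neighbors, until all pressures, and hence all volumes, agree. Markó and Timár [MT] asked whether this picture can be turned into a canonical allocation rule of optimal tail. Proposition 3.2 gives a precise version of the picture whose limit is the Brenier allocation, so Theorem 1.1 answers the question affirmatively.

Here are the definitions. A *weak fractional allocation rule* is a measurable, translation-equivariant family of functions $q(\xi,\cdot)\ge0$, $\xi\in\omega$, with $\sum_\xi q(\xi,x)\le1$ for almost every $x$. It is a *fractional allocation rule* if every $q(\xi,\cdot)$ has integral 1, and an *allocation rule* if these functions are also indicators. Its *cost* is $\mathbf E'\int|x|^2q(0,x)\,dx$.

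We use the following theorem of Huesmann and Sturm [HS]. For $d\ge3$ the least cost of a fractional allocation rule is finite and is attained by a unique rule. This rule is an allocation rule, and its map $T$ is the gradient of a convex function. By uniqueness, it commutes with all isometries.

For every allocation rule, mass transport gives
$$
e^{-|B_1|R^d}=\mathbf P[\omega\cap B_R=\varnothing]\le\mathbf P[|T(0)|>R]\le\mathbf P'[\operatorname{rad}C_0>R].\tag{1.2}
$$
Thus the order $R^d$ is optimal. The strict inequality $\kappa_d<|B_1|$ says that an empty ball of radius $R$ is not the cheapest way to produce a displacement $R$ in the Brenier allocation.

The finite problem goes back to Ajtai, Komlós and Tusnády [AKT]. In infinite volume, Holroyd and Peres [HP] reached the optimal order with extra randomness. The gravitational allocation [CPPR] is canonical, but its tail is $\exp(-R^{1+o(1)})$. Markó and Timár [MT] obtained the optimal order without extra randomness, by averaging the algorithm of [AKT] over dyadic grids.

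Closest to our work is the regularity theory of Goldman, Huesmann and Otto [GHO], which localizes the linearization of [CLPS, AST]: above a random scale, the displacement is close to the smoothed gravitational field. Goldman and Huesmann [GH] derived pointwise estimates from it. Goldman, Koch and Trevisan [GKT] recently developed such a theory for other powers of the distance, with a stretched exponential moment for the random scale.

Our Lemma 2.4 is modelled on [GHO], and a bound $Ce^{-cR^d}$ with unspecified $c$ can probably also be extracted from that paper. Linearization cannot give the constant, because long cells are created at the scale where it fails. The $L^2$ error of $T_n$ is studied in [AGT, MBNW]. To our knowledge, Theorems 1.1–1.3 are new.

### 1.1. Outline

Rescale space by $R$. A configuration then looks like a density $\rho$ with probability about $\exp(-R^dH(\rho))$. The main task is to show that the rescaled map is a monotone map onto $\rho$ to which Theorem 1.2 applies, and to prove that theorem.

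For this we write $H(\rho)$ as the integral of a nonnegative convex function of $D^2\psi$. For compactly supported perturbations of the identity, this is the convexity discovered by McCann [Mc]. In infinite volume the two expressions differ by a term at infinity, and we must show that it vanishes when nothing is known except a growth bound. Convexity then lets us smooth and truncate the map, which leads to (1.1).

Section 2 states the deterministic lemmas. Section 3 treats the allocation, and Section 4 treats finite samples. The longer deterministic proofs are in Section 5. Positive constants $c,C$ may change from line to line.

## 2. Monotone maps, entropy, bounds

A *potential* is a function $u$ on $\mathbb R^d$ such that $\psi=|x|^2/2+u$ is convex. Put $\partial u(x)=\partial\psi(x)-x$, and let $\rho_u$ be the image of Lebesgue measure under $\nabla\psi$. Every subgradient is a convex combination of limits of gradients, so bounds on $\nabla u$ extend to $\partial u$.

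Fix a smooth radial probability density $\eta$ with compact support in $B_1$, and let $\eta_s=s^{-d}\eta(\cdot/s)$. A potential is *admissible* if $|\nabla u(x)|\le A(1+|x|)^{1/4}$ for some $A$. It is *centered* if $\eta_s*\nabla u(0)\to0$ as $s\to\infty$.

We use three standard facts.

**(M)** If $p\in\partial u(x)$, then $|\nabla u|\ge|p|/2$ almost everywhere on $B(x+p/4,|p|/10)$. Indeed, monotonicity gives $\nabla u(z)\cdot e\ge p\cdot e-|z-x|$ for $e=(z-x)/|z-x|$.

**(S)** Suppose that convex functions converge locally uniformly to $|x|^2/2+u$, with $u$ admissible. Then their gradients converge almost everywhere, and limits of subgradients are subgradients. If $u$ is $C^1$, the subgradients converge locally uniformly. Preimages of compact sets under the gradients stay bounded, so the images of Lebesgue measure converge vaguely to $\rho_u$.

**(V)** $H(\rho)=\sup_{\varphi\in C_c}\big(\int\varphi\,d\rho-\int(e^\varphi-1)\,dx\big)$, and a fixed countable family of $\varphi$ suffices.

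For a symmetric matrix $X\ge-I$, put $\Phi(X)=\operatorname{tr}X-\log\det(I+X)$. This function is convex, vanishes at $0$, and is at least $c\min(|X|,|X|^2)$. The Hessian $D^2u$ of a potential is a measure whose singular part is nonnegative. Let $\nabla^2u$ be the density of its absolutely continuous part, and define
$$
\sigma_u=\Phi(\nabla^2u)\,dx+(\text{singular part of }\Delta u).
$$
Jensen's inequality gives
$$
\Phi\big(D^2(\eta_s*u)\big)\le\eta_s*\sigma_u.\tag{2.1}
$$

**Lemma 2.1.** *Let $d\ge2$. If $u$ is admissible and $H(\rho_u)<\infty$, then $\sigma_u(\mathbb R^d)=H(\rho_u)$. In particular, if $\rho_u$ is Lebesgue measure, then $u$ is affine.*

The last sentence is also a case of the Jörgens–Calabi–Pogorelov theorem.

**Lemma 2.2.** *Let $d\ge3$. Then $0<\kappa_d<|B_1|$. If $u$ is admissible and $\sigma_u(\mathbb R^d)<\infty$, then there is a vector $b$ such that*
$$
\kappa_d\|\nabla u-b\|_\infty^d\le\sigma_u(\mathbb R^d).
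$$
*For every bounded, compactly supported probability density $\eta'$, we have $\int\eta'_s\nabla u\to b$ as $s\to\infty$.*

Call $u$ a *test potential* if $u\in C_c^\infty$ and $I+D^2u>0$. Then $\rho_u$ is smooth, positive, and equal to 1 outside a compact set, and $H(\rho_u)=-\int\log\det(I+D^2u)$. Replacing $u$ by $t^2u(\cdot/t)$ multiplies this integral by $t^d$ and $\max|\nabla u|$ by $t$. Hence Theorem 1.2, including its sharpness, follows from Lemmas 2.1 and 2.2.

**Lemma 2.3.** *Let $d\ge3$, and let $u_0$ be a test potential. If $u$ is admissible and centered and $\rho_u=\rho_{u_0}$, then $\nabla u=\nabla u_0$.*

*Proof.* The Legendre transforms $\psi^*$ and $\psi_0^*$ both solve $\det D^2v=\rho_{u_0}$ in the Alexandrov sense, and hence in the viscosity sense. Caffarelli and Li [CL, Theorem 1.2] proved the following for $d\ge3$. If the right side is continuous, positive, and equal to 1 outside a compact set, then every entire convex solution is a quadratic polynomial plus $O(|y|^{2-d})$ at infinity.

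As $u$ is admissible and centered, the polynomial for $\psi^*$ is $|y|^2/2$ plus a constant. So $\psi^*-\psi_0^*$ has a limit at infinity. By the comparison principle on large balls, it is constant. ∎

For a signed measure $\nu$, put
$$
\|\nu\|_{y,s}=s^{-d}\sup\Big\{\Big|\int\varphi\Big(\frac{z-y}{s}\Big)\nu(dz)\Big|:\ \varphi\in C_c^\infty(B_1),\ \|\varphi\|_{C^{d+1}}\le1\Big\}.
$$
Let $\mathcal T_A$ be the set of potentials that satisfy
$$
u(0)=0,\qquad|\nabla u(x)|\le A(1+|x|)^{1/4},\qquad|\eta_s*\nabla u(0)|\le As^{-1/4}\quad(s\ge1).
$$
It is compact under locally uniform convergence, and its elements are admissible and centered.

**Lemma 2.4.** *There is $A_0=A_0(d)$ with the following property. Let $u$ be a centered potential with $u(0)=0$ and $|\nabla u(x)|=O(|x|^{d/(d+2)})$ at infinity. If*
$$
\|\rho_u-dx\|_{y,s}\le s^{-5/4}\qquad\text{whenever }s\ge1\text{ and }|y|\le s^5,\tag{2.2}
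$$
*then $u\in\mathcal T_{A_0}$.*

Lemmas 2.1, 2.2 and 2.4 are proved in Section 5.

## 3. The allocation rule

Let $d\ge3$, and write the Brenier allocation as $T(x)=x+\nabla u(x)$ with $u(0)=0$. Put $u^R(x)=R^{-2}u(Rx)$. Then
$$
\rho_{u^R}=\omega^R:=R^{-d}\sum_{\xi\in\omega}\delta_{\xi/R}.
$$

**Lemma 3.1.** *For every $L$ there is $A$ such that $\mathbf P[u^R\notin\mathcal T_A]\le Ce^{-LR^d}$ for all $R\ge1$.*

*Proof.* The field $\nabla u$ is stationary, ergodic and square integrable, and it has mean zero by reflection symmetry. By the ergodic theorem, almost surely $u$ is centered and $\int_{B_r}|\nabla u|^2=O(r^d)$. If $p\in\partial u(x)$, then (M) gives $|p|^{d+2}=O((1+|x|+|p|)^d)$. So $u$ has the growth required in Lemma 2.4, and it remains to check (2.2).

Let $\nu=\omega^R-dx$. Expand the test functions in Fourier series on $[-1,1]^d$. This gives
$$
\|\nu\|_{y,s}\le C\sum_{k\in\mathbb Z^d}(1+|k|)^{-d-1}|Z_k|,\qquad Z_k=s^{-d}\int_{y+[-s,s]^d}e^{i\pi k\cdot(z-y)/s}\,\nu(dz).
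$$
For $0\le\lambda\le(Rs)^d/2$ we have $\mathbf Ee^{\lambda|Z_k|}\le4\exp(C\lambda^2/(Rs)^d)$. By the inequalities of Jensen and Markov,
$$
\mathbf P[\|\nu\|_{y,s}>t]\le C\exp(-c(Rs)^dt^2),\qquad 0<t\le1 .
$$

Changing $s$ by a bounded factor and $y$ by $O(s)$ changes the test functions by a bounded factor in $C^{d+1}$. It therefore suffices to verify (2.2), with a smaller constant, for $s=2^j$ and $O(s^{4d})$ points $y$ at each scale. The probability of failure is at most
$$
C\sum_{j\ge0}2^{4dj}\exp\big(-cR^d2^{j(d-5/2)}\big)\le Ce^{-cR^d}.
$$

Apply this at scale $BR$, where $B\ge1$ and $cB^d\ge L$. If $u^{BR}\in\mathcal T_{A_0}$, then $u^R\in\mathcal T_A$ for some $A$ depending only on $B$ and $d$. ∎

*Proof of Theorem 1.1.* Fix $\varepsilon\in(0,1/2)$, and take $A$ from Lemma 3.1 with $L=\kappa_d+1$.

*Upper bound.* Let $\mathcal K$ consist of those $v\in\mathcal T_A$ for which there are $x$ and $p\in\partial v(x)$ with $|x+p|\le1$ and $|p|\ge1$. By (S), this set is compact. By Lemmas 2.1 and 2.2, $H(\rho_v)\ge\kappa_d$ on $\mathcal K$. By (V) and compactness, there are finitely many $\varphi_i\in C_c$ such that each $v\in\mathcal K$ satisfies
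$$
\int\varphi_i\,d\rho_v-\int(e^{\varphi_i}-1)\,dx>\kappa_d-\varepsilon
$$
for some $i$. For $\rho_v=\omega^R$, each of these inequalities has probability at most $e^{-(\kappa_d-\varepsilon)R^d}$, by Chernoff's bound.

Let $F$ be the event that some center $\xi\in B_1$ has a point of its cell at distance more than $R$ from $\xi$. On $F$, either $u^R\in\mathcal K$ or $u^R\notin\mathcal T_A$. Hence $\mathbf P[F]\le Ce^{-(\kappa_d-\varepsilon)R^d}$. By Hölder's inequality,
$$
|B_1|\,\mathbf P'[\operatorname{rad}C_0>R]\le\mathbf E[\omega(B_1);F]\le C_\varepsilon\mathbf P[F]^{1-\varepsilon}.
$$

*Lower bound.* Choose a test potential $u_0$ with $\max|\nabla u_0|>1$ and $H(\rho_{u_0})<\kappa_d+\varepsilon$. Put $G=\{|\nabla u_0|>1\}$.

There is a vague neighborhood $U$ of $\rho_{u_0}$ such that every $v\in\mathcal T_A$ with $\rho_v\in U$ has $|\nabla v|>1$ on at least half of $G$. Otherwise a sequence of counterexamples would converge to some $v$ with $\rho_v=\rho_{u_0}$. Lemma 2.3 would give $\nabla v=\nabla u_0$, contradicting (S).

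Changing the intensity of $R^d\omega^R$ to $R^d\rho_{u_0}$ and applying the law of large numbers gives the usual estimate
$$
\mathbf P[\omega^R\in U]\ge\exp\big(-(H(\rho_{u_0})+o(1))R^d\big).\tag{3.1}
$$
By stationarity, for large $R$,
$$
\mathbf P[|T(0)|>R]\ge\tfrac12\,\mathbf P[\omega^R\in U,\ u^R\in\mathcal T_A]\ge e^{-(\kappa_d+\varepsilon)R^d}.
$$

Let $\varepsilon\to0$ and use (1.2). The bounds on $\kappa_d$ are in Lemma 2.2, and the diameter is at most twice the radius. ∎

We now return to the gas. For a weak fractional allocation rule $q$, let $v=\int q(0,x)\,dx$ be the volume of the typical cell, and put
$$
\mathcal G_t(q)=\mathbf E'\Big[\int|x|^2q(0,x)\,dx-t\log v\Big],\qquad t>0 .
$$
Energies of this type are used in particle methods for porous media [N].

To see the meaning of $\mathcal G_t$, consider the analogous sum over finitely many centers. Its minimizer gives $x$ to the center that maximizes $p_\xi-|x-\xi|^2$, provided that the maximum is positive. Here $p_\xi$ is $t$ divided by the volume of the cell, which is the pressure of an ideal gas at temperature $t$. For small $t$ the cells are disjoint balls. As $t$ grows they meet, and each wall is displaced toward the side of lower pressure.

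**Proposition 3.2.** *Let $d\ge3$. Each $\mathcal G_t$ has a minimizer $q_t$, and any choice of minimizers satisfies*
$$
\mathbf E'\int|q_t(0,x)-1_{C_0}(x)|\,dx\to0\qquad(t\to\infty).
$$

*Proof.* Identify a rule with the function $q(0,\cdot)\in L^1(\mathbf P'\otimes dx)$. The rules form a closed convex set. Mass transport gives $\mathbf E'v\le1$, so
$$
\mathbf E'[-\log v]\ge\mathbf E'[v-1-\log v]\ge0 .
$$
Rules of bounded cost form a weakly compact set, since $0\le q\le1$ and the cost controls the mass far from the origin. The functional $\mathcal G_t$ is convex and lower semicontinuous. So it has a minimizer.

Let $c_*$ be the cost of the Brenier allocation. Then $\mathcal G_t(q_t)\le c_*$. Hence $q_t$ has cost at most $c_*$, and its volume $v$ tends to 1 in $L^1$. Every weak limit point of $q_t$ is therefore a fractional allocation rule of cost at most $c_*$. By uniqueness, it is $1_{C_0}$. For functions with values in $[0,1]$, weak $L^1$ convergence to an indicator implies norm convergence. ∎

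## 4. Finite samples

Put
$$
w=\psi_n-\psi,\qquad M_n=\|\nabla w\|_\infty,\qquad Q_x=D^2\psi(x),\qquad J_x=\sqrt{f(x)g(Tx)},\qquad r_n=(\log n/n)^{1/d}.
$$
Let $\Gamma_n$ be the grid of mesh $1/\lceil n^{1/d}\rceil$ in the torus. Constants may now depend on $f$ and $g$. Since $g_n\to g$ and $\psi$ is $C^1$, stability of optimal maps gives $M_n\to0$ almost surely.

It suffices to prove almost sure convergence along a subsequence of any given subsequence. So, given countably many sequences of events whose probabilities tend to 1, we may assume that each of them occurs for all large $n$. In particular, by Bernstein's inequality,
$$
g_n(S)=g(S)\big(1+O((r_n/s)^{1/2})\big)\quad\text{for all dyadic cubes }S\text{ of side }s\ge r_n.\tag{4.1}
$$

*Blow-ups.* Take points $x=x_n$ and lengths $R=R_n\to0$ with $M_n=O(R)$. The map
$$
z\mapsto R^{-1}Q_x^{-1/2}\big(T_n(x+RQ_x^{-1/2}z)-Tx\big)=z+o(1)+R^{-1}Q_x^{-1/2}\nabla w(x+RQ_x^{-1/2}z)
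$$
is the gradient of a convex function. Along a subsequence it converges to $z+\nabla u(z)$, where $u$ is a potential with bounded gradient. We call $u$ a *blow-up*. Since $\det Q_x=f(x)/g(Tx)$, fact (S) shows that $\rho_u$ is the vague limit of
$$
\omega_{x,R}=\frac1{nR^dJ_x}\sum_i\delta_{R^{-1}Q_x^{-1/2}(Y_i-Tx)},
$$
where the sample is extended periodically.

*The linear field.* Let $a(z)=f(z)Q_z^{-1}$. For a point $x$, a unit vector $e$ and $0<\ell\le1/4$, let $\gamma$ be the periodic solution of
$$
\operatorname{div}(a\nabla\gamma)=e\cdot\nabla\eta_\ell(\cdot-x),\qquad\int\gamma f=0 .
$$
Put $\zeta=\gamma\circ T^{-1}$, and define the vector $E_\ell(x)$ by $e\cdot E_\ell(x)=\frac1n\sum_i\zeta(Y_i)$. The standard estimates for the Green function of a smooth elliptic operator give
$$
|D^k\zeta(y)|\le C(\ell+|y-Tx|)^{1-d-k},\qquad k=0,1,2.\tag{4.2}
$$

We have $e\cdot E_\ell(x)=\int(\zeta\circ T_n-\zeta\circ T)f$. Expand the integrand to first order in $\nabla w$. The linear term is $\int a\nabla\gamma\cdot\nabla w=e\cdot\eta_\ell*\nabla w(x)$. Estimating the remainder by (4.2) gives
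$$
|\eta_\ell*\nabla w(x)-E_\ell(x)|\le CM_n^2/\ell\qquad(\ell\ge M_n).\tag{4.3}
$$

**Lemma 4.1.** *Suppose that $m_n\ge M_n$, $m_n\to0$ and $m_n/r_n\to\infty$. Fix $K\ge1$, and let $\ell\in[Km_n,2Km_n]$ be a power of $2$. Then*
$$
\Big|M_n-\max_{\Gamma_n}|E_\ell|\Big|\le(C/K+o(1))\,m_n .
$$

*Proof.* By (4.1), every blow-up at scale $m_n$ has $\rho_u$ equal to Lebesgue measure. By Lemma 2.1 it is affine. So (S) gives $\|\nabla w-\eta_\ell*\nabla w\|_\infty=o(m_n)$. The field $\eta_\ell*\nabla w$ has Lipschitz constant at most $C$, and the mesh of $\Gamma_n$ is $o(m_n)$. Now apply (4.3). ∎

*Proof of Theorem 1.3 for $d\ge3$.* By (4.2) and Bernstein's inequality, we may assume that
$$
\max_{\Gamma_n}|E_\ell|\le Cr_n(r_n/\ell)^{1/2}\quad\text{for all dyadic }\ell\in[r_n,1/4].
$$
It follows that $M_n=O(r_n)$. Otherwise Lemma 4.1, applied along a subsequence with $m_n=M_n$ and large $K$, gives a contradiction.

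From now on we blow up at points $x\in\Gamma_n$, with $R=R_x=r_nJ_x^{-1/d}$. Then $nR^dJ_x=\log n$. By (4.3), $|\eta_\ell*\nabla w(x)|\le Cr_n(r_n/\ell)^{1/2}$ for dyadic $\ell\ge Cr_n$. So every blow-up of finite entropy has $b=0$ in Lemma 2.2, and is centered.

For $\varphi\in C_c$ and $\varepsilon>0$, Chernoff's bound gives, uniformly in $x$,
$$
\mathbf P\Big[\int\varphi\,d\omega_{x,R_x}-\int(e^\varphi-1)>1+\varepsilon\Big]\le n^{-1-\varepsilon+o(1)}.
$$
Take a union bound over $\Gamma_n$. By (V), we may assume that every blow-up has $H(\rho_u)\le1$. By Lemmas 2.1 and 2.2, it then satisfies $|\nabla u|\le\kappa_d^{-1/d}$. Blowing up at the grid point nearest to a point where $M_n$ is nearly attained gives
$$
M_n\le(\kappa_d^{-1/d}+o(1))\max_xR_x\|Q_x\|^{1/2}=(\Lambda+o(1))\,\kappa_d^{-1/d}r_n .
$$

For the lower bound, let $x_*$ attain the maximum in $\Lambda$, and let $e$ be a unit eigenvector for the largest eigenvalue of $Q_{x_*}$. Fix $t<\kappa_d^{-1/d}$. After a translation and a rotation, (1.1) provides a test potential $u_0$ with $\nabla u_0(0)=te$ and $H:=H(\rho_{u_0})<1$.

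Fix a neighborhood of $x_*$, and a vague neighborhood $U$ of $\rho_{u_0}$ defined by finitely many test functions. The former contains $n^{1-o(1)}$ grid points at mutual distances at least $r_n\log n$. For a Poisson sample of intensity $ng$, the events $\{\omega_{x,R_x}\in U\}$ at these points are independent. As in (3.1), each has probability at least $n^{-H-o(1)}$. So they all fail with probability at most $\exp(-n^c)$. Conditioning on having exactly $n$ points multiplies this bound by at most $C\sqrt n$.

A diagonal argument now gives grid points $x_n\to x_*$ with $\omega_{x_n,R_{x_n}}\to\rho_{u_0}$. By Lemma 2.3, the blow-up at these points has gradient $\nabla u_0$. Hence
$$
M_n\ge(t-o(1))R_{x_*}\|Q_{x_*}\|^{1/2}=(t\Lambda-o(1))r_n .\qquad\blacksquare
$$

*Proof of Theorem 1.3 for $d=2$.* Freeze the coefficients at $x$, and write $a=a(x)$ and $z'=z-x$. For $|z'|\ge2\ell$, the expansion of the Green function gives
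$$
\gamma(z)=\frac{e\cdot a^{-1}z'}{2\pi\sqrt{\det a}\ (z'\cdot a^{-1}z')}+O\big(|z'|^{-1/2}+\ell|z'|^{-2}\big).
$$
Since $\det a=J_x^2$, integration yields, for $\ell\le s<s'\le1$,
$$
\int_{s<|y-Tx|\le s'}\zeta^2g=v(x,e)\log(s'/s)+O(1),\qquad v(x,e)=\frac{e\cdot Q_xe}{4\pi J_x}.\tag{4.4}
$$
The disc $|y-Tx|\le\ell$ contributes $O(1)$. The maximum of $v$ is $v_*=\Lambda^2/(4\pi)$. Put $a_n=\log n/\sqrt n$. We must show that $M_n/a_n\to\sqrt{v_*}$.

If $\ell\ge a_n$, then $|\zeta|/\sqrt n\le C/\log n$. So for each fixed $\lambda$,
$$
\log\mathbf E\exp(\lambda\sqrt n\,e\cdot E_\ell(x))\le(\tfrac14\lambda^2v_*+o(1))\log n .
$$
Hence $\mathbf P[e\cdot E_\ell(x)>ta_n]\le n^{-t^2/v_*+o(1)}$. Take a union bound over $\Gamma_n$, over dyadic $\ell\in[a_n,1/4]$, and over a fine finite set of directions. Lemma 4.1 with $m_n=\max(M_n,a_n)$ and $K\to\infty$ gives $\limsup M_n/a_n\le\sqrt{v_*}$.

We can now take $m_n=Ca_n$ in Lemma 4.1. It remains to bound $\max_{\Gamma_n}|E_\ell|$ from below for deterministic $\ell\asymp a_n$. We use the multiscale second moment method in the form given by Kistler [K].

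Fix $t<\sqrt{v_*}$ and a large integer $N$. Choose $e$ and a disc $U$ with $\inf_Uv(\cdot,e)>t^2$. Let $\Pi$ be a Poisson process of intensity $n'g$, where $n'=n-n^{3/4}$. With probability tending to 1, the sample can be obtained by adding at most $2n^{3/4}$ independent points to $\Pi$.

Put $s_j=n^{-j/(2N)}$. For $x\in\Gamma_n\cap U$ and $5\le j<N$, define
$$
X_j(x)=n^{-1/2}\int_{s_j<|y-Tx|\le s_{j-1}}\zeta\,d(\Pi-n'g).
$$
By (4.4), $\log\mathbf Ee^{\lambda X_j(x)}=(\lambda^2v(x,e)/(4N)+o(1))\log n$, uniformly in $x$. The Gärtner–Ellis theorem shows that, for large $n$,
$$
\mathbf P[X_j(x)\ge(t/N)\log n]\ge n^{-1/N}.
$$
Let $G(x)$ be the intersection of these $N-5$ independent events.

If $|Tx-Tx'|>2s_4$, then $G(x)$ and $G(x')$ are independent. Otherwise let $j\le N$ be the largest index with $|Tx-Tx'|\le2s_{j-1}$. Discard the conditions with indices $j-1,j$ at $x$, and those with indices $5,\dots,j$ at $x'$. The remaining annuli are disjoint, so
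$$
\mathbf P[G(x)\cap G(x')]\le n^{(j-2)/N}\,\mathbf P[G(x)]\,\mathbf P[G(x')].
$$
Such pairs form a fraction $O(n^{-(j-1)/N})$ of all pairs. Thus the variance of $\sum_x1_{G(x)}/\mathbf P[G(x)]$ is negligible compared with its squared mean. With probability tending to 1, some $G(x)$ occurs. Choose such an $x$ as a function of $\Pi$.

The integral of $\zeta^2g$ outside the annuli is at most $C\log n/N$. By Chernoff's bound and a union bound, the corresponding part of $n^{-1/2}\int\zeta\,d(\Pi-n'g)$ is at most $C\log n/\sqrt N$ in absolute value at all grid points, with probability tending to 1. Given $\Pi$, the added points contribute a variable of mean zero and variance $o(1)$ to $\sqrt n\,e\cdot E_\ell(x)$. Therefore
$$
e\cdot E_\ell(x)\ge\big(t(1-5/N)-C/\sqrt N-o(1)\big)a_n .
$$
Let $N\to\infty$, $t\uparrow\sqrt{v_*}$ and $K\to\infty$. ∎

**Remark 4.2.** We do not know $\kappa_d$ in closed form. Formally, a minimizer in (1.1) solves Abreu's equation $\sum_{i,j}\partial_i\partial_j\big((D^2\psi)^{-1}\big)_{ij}=0$ away from the point of largest displacement.

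**Question 4.3.** Do Theorems 1.1 and 1.3 have analogues for the optimal matching of two random point sets, or for other powers of the distance? Our proofs use both that the source has a smooth density and that the displacement is a gradient.

## 5. Proofs of Lemmas 2.1, 2.2 and 2.4

Since $\Phi(X)\ge c\min(|X|,|X|^2)$, the Hessian of a potential can be split as
$$
|D^2u|\le\alpha\,dx+\beta,\qquad\alpha^2\,dx+\beta\le C\sigma_u,\tag{5.1}
$$
where $\alpha\ge0$ is a function and $\beta\ge0$ is a measure. Fix cutoffs $\chi_r=\chi_1(\cdot/r)$ with values in $[0,1]$, equal to 1 on $B_r$ and supported in $B_{2r}$.

*Proof of Lemma 2.1.* Write $D=\nabla u$, $T=\nabla\psi$, $S=\nabla\psi^*$, and abbreviate $\rho_u,\sigma_u,H(\rho_u)$ to $\rho,\sigma,H$. Since $\rho$ has a density, for almost every $x$ we have
$$
S(Tx)=x,\qquad\rho(Tx)\det(I+\nabla^2u(x))=1 ;
$$
see [Mc, Theorem 4.4]. For $\chi\in C_c^\infty$, put
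$$
N(\chi)=\int\chi\,\Delta u+\int\big(\chi(y)-\chi(Sy)\big)\,dy .
$$
The change of variables $y=Tx$ gives
$$
\int\chi\,d\sigma=\int\chi(Sy)\,h(\rho(y))\,dy+N(\chi),\tag{5.2}
$$
$$
\int\chi\,\Delta u=\int\chi(Sy)\,(1-\rho(y))\,dy+N(\chi).\tag{5.3}
$$
We must show that $N(\chi_r)\to0$.

Fix $K\ge6$, and let $r$ be large. All estimates below take place in $B_{3Kr}$, where $|D|$ and $|y-Sy|$ are at most some $m=O(r^{1/4})$. Constants $C$ depend only on $d$, and $o(1)$ refers to $r\to\infty$.

*Step 1: a Poincaré inequality.* Let $\Omega$ be a ball, or a dilate of $B_3\setminus B_{1/2}$, of diameter $\varrho\ge m$. Let $b$ be the mean of $D$ over $\Omega$. Then
$$
\int_\Omega|D-b|^2\le C\varrho^2\sigma(\Omega).\tag{5.4}
$$
Indeed, let $\mathcal I$ denote convolution with $|x|^{1-d}$ of a measure restricted to $\Omega$. Then $|D-b|\le C\mathcal I\alpha+C\mathcal I\beta$, and also $|D-b|\le2m$. So $|D-b|^2\le C(\mathcal I\alpha)^2+Cm\,\mathcal I\beta$. Integrate, and use Young's inequality and (5.1).

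*Step 2: a bound on $N$.* If $\Omega$ contains the $10m$-neighborhood of $\operatorname{supp}\nabla\chi$ and $|b|\le m$, then
$$
|N(\chi)|\le C\|D^2\chi\|_\infty\Big(\int_\Omega|D-b|^2+m^2\int_\Omega h(\rho)\Big).\tag{5.5}
$$
Subtracting $b\cdot x$ from $u$ translates $\rho$ and leaves $N$ unchanged. So we may take $b=0$, at the price of doubling $m$. Let
$$
\tilde u(y)=\tfrac12|y|^2-\psi^*(y)=\min_x\big(u(x)+\tfrac12|x-y|^2\big),\qquad\tilde D(y)=\nabla\tilde u(y)=y-Sy .
$$
Taylor's formula and integration by parts give
$$
N(\chi)=\int\Delta\chi\,(u-\tilde u)+O\Big(\|D^2\chi\|_\infty\int_{\Omega'}|\tilde D|^2\Big),
$$
where $\Omega'$ is the $2m$-neighborhood of $\operatorname{supp}\nabla\chi$. The minimum defining $\tilde u(y)$ is attained at $Sy$, so convexity of $\psi$ gives $0\le u-\tilde u\le D\cdot\tilde D$. Finally,
$$
\int_{\Omega'}|\tilde D|^2\le2\int_{\Omega'}|\tilde D|^2\rho+4m^2\,|\Omega'\cap\{\rho<\tfrac12\}|\le2\int_\Omega|D|^2+Cm^2\int_\Omega h(\rho).
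$$
This proves (5.5).

*Step 3: $\sigma$ is finite.* By (5.2) and (5.5),
$$
\sigma(B_r)\le CH+Cr^{-2}\inf_b\int_{B_{3r}}|D-b|^2.\tag{5.6}
$$
In particular, $\sigma(B_r)=O(r^{d-3/2})$.

Let $\ell=r^{1/2}$ and $v=\eta_\ell*u$. Applying (5.4) on balls of radius comparable to $\ell$ gives $\int_{B_{3r}}|D-\nabla v|^2\le C\ell^2\sigma(B_{4r})$. By (5.6) and the ordinary Poincaré inequality,
$$
\sigma(B_r)\le CH+C\int_{B_{3r}}|D^2v|^2+o(1)\,\sigma(B_{4r}).\tag{5.7}
$$
Write $v$ on $B_{Kr}$ as a harmonic function plus the Newtonian potential of $1_{B_{Kr}}\Delta v$. This gives
$$
\int_{B_{3r}}|D^2v|^2\le CK^{-d}\int_{B_{Kr}}|D^2v|^2+C\int_{B_{Kr}}(\Delta v)^2.\tag{5.8}
$$
On $B_{Kr}$ we have $|D^2v|\le Cm/\ell=o(1)$. By (2.1), the first integral on the right is therefore at most $C\sigma(B_{2Kr})$.

For the second integral, apply (5.3) and (5.5) with $\chi=\eta_\ell(x-\cdot)$ and $\Omega=B(x,2\ell)$. Let $\bar h(x)$ be the mean of $h(\rho)$ over this ball. It is at most 1 for large $r$. Since $|t-1|\le C(\sqrt{h(t)}+h(t))$, we get
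$$
|\Delta v(x)|\le C\sqrt{\bar h(x)}+C\ell^{-d-2}\inf_b\int_{B(x,2\ell)}|D-b|^2 .
$$
The last term is at most $Cm^2/\ell^2=o(1)$. By (5.4), it is also at most $C\ell^{-d}\sigma(B(x,2\ell))$. Squaring and integrating gives
$$
\int_{B_{Kr}}(\Delta v)^2\le CH+o(1)\,\sigma(B_{2Kr}).
$$

Together with (5.7) and (5.8), this yields
$$
\sigma(B_r)\le CH+(CK^{-d}+o(1))\,\sigma(B_{2Kr}).
$$
Choose $K$ so that the last coefficient is at most $(2K)^{1-d}$ for all large $r$. Iterating and using $\sigma(B_r)=O(r^{d-3/2})$ gives $\sigma(\mathbb R^d)\le CH$.

*Step 4: the term at infinity vanishes.* Apply (5.4) and (5.5) with $\Omega=B_{3r}\setminus B_{r/2}$. We obtain
$$
|N(\chi_r)|\le C\sigma(\Omega)+Cm^2r^{-2}H\to0 .
$$
Now (5.2) gives $\sigma(\mathbb R^d)=H$. If $H=0$, then $D^2u=0$ by (5.1). ∎

*Proof of Lemma 2.2.* We first show that $\kappa_d>0$. Let $u$ be as in (1.1), and put $\Sigma=\sigma_u(\mathbb R^d)$. By (M), $|\nabla u|\ge1/2$ on a ball of radius $1/10$, which we may center at the origin. Integrating the inequality $|\nabla u|\le C|x|^{1-d}*|D^2u|$ over this ball gives
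$$
c\le\int(1+|y|)^{1-d}|D^2u(y)|\,dy\le C(\sqrt\Sigma+\Sigma).
$$
Here we used (5.1) and the fact that $(1+|y|)^{1-d}\in L^2\cap L^\infty$ for $d\ge3$. So $\kappa_d>0$.

Next let $u$ be admissible with $\Sigma=\sigma_u(\mathbb R^d)<\infty$, and put $v=(1-\varepsilon)\,\eta_\varepsilon*u$. By (5.1), $D^2v$ is bounded. Also $D^2v\ge-(1-\varepsilon)I$, and $\int\Phi(D^2v)\le\Sigma$ by (2.1) and convexity. Hence $D^2v\in L^2$. By Sobolev's inequality there is a vector $b$ such that
$$
\nabla v-(1-\varepsilon)b\in L^{2d/(d-2)}.
$$
The mean of $|\nabla u-\eta_\varepsilon*\nabla u|$ over $B_s$ is at most $C\varepsilon s^{-d}|D^2u|(B_{s+1})$, which tends to 0 by (5.1). So the averages in the lemma converge to $b$. In particular, $b$ does not depend on $\varepsilon$. Subtracting $b\cdot x$ from $u$, we may assume that $b=0$.

Let $\Omega=B_{2r}\setminus B_r$, let $\bar v$ be the mean of $v$ over $\Omega$, and put $v_r=\chi_r(v-\bar v)$. Then $D^2v_r=\chi_rD^2v+W_r$, where $W_r$ is supported in $\overline\Omega$. Admissibility gives $\|W_r\|_\infty=O(r^{-3/4})$. By the inequalities of Poincaré and Hölder,
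$$
\|W_r\|_2^2\le Cr^{-2}\int_\Omega|\nabla v|^2\le C\|\nabla v\|^2_{L^{2d/(d-2)}(\Omega)}\to0 .
$$
So $v_r$ is a test potential for large $r$. For $X\ge-(1-\varepsilon)I$ and $|W|\le\varepsilon/2$, we have
$$
\Phi(X+W)\le\Phi(X)+C_\varepsilon(|X||W|+|W|^2).
$$
Since $\Phi(\chi_rD^2v)\le\Phi(D^2v)$, it follows that $\int\Phi(D^2v_r)\le\Sigma+o(1)$. By (1.1) and scaling, $\kappa_d\|\nabla v_r\|_\infty^d\le\Sigma+o(1)$. Letting $r\to\infty$ and then $\varepsilon\to0$ proves the inequality.

It remains to show that $\kappa_d<|B_1|$. Let $u_0$ be the radial potential with
$$
x+\nabla u_0(x)=x(1+|x|^{-d})^{1/d}.
$$
Its image measure is Lebesgue measure outside $B_1$, so $\sigma_{u_0}(\mathbb R^d)=|B_1|$ by Lemma 2.1. Also $\partial u_0(0)=\overline{B_1}$.

Take an odd function $v\in C_c^\infty$ that equals $x_1$ near the origin. On the support of $D^2v$, the matrix $I+D^2u_0$ is smooth and positive definite. So $u_0+\varepsilon v$ is a centered admissible potential for small $|\varepsilon|$, and the total mass of its measure $\sigma$ is a smooth function of $\varepsilon$. This function is even, by the symmetry $x\mapsto-x$. For $\varepsilon>0$, the inequality just proved gives
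$$
\kappa_d(1+\varepsilon)^d\le|B_1|+O(\varepsilon^2).
$$
Hence $\kappa_d<|B_1|$. ∎

*Proof of Lemma 2.4.* Choose $x_0$ with $0\in\partial\psi(x_0)$, and put $v(x)=u(x_0+x)+x_0\cdot x$. This is a potential with $\rho_v=\rho_u$ and $0\in\partial v(0)$. Write
$$
\nu=\rho_v-dx,\qquad M(r)=\sup_{B_r}|\nabla v|,\qquad D_s=\eta_s*\nabla v .
$$

*Step 1: comparing two averages.* If $|\nabla v|\le m\le s/2$ on $B(x,4s)$, then
$$
|D_s(x)-D_{2s}(x)|\le Cs\|\nu\|_{x,2s}+Cm^2/s.\tag{5.9}
$$
By Newton's theorem, $\eta_s-\eta_{2s}=\Delta\zeta$ for a radial $\zeta\in C_c^\infty(B_{2s})$, with $|D^k\zeta|\le C_ks^{2-d-k}$. Put $\varphi=\partial_i\zeta(\cdot-x)$. Integration by parts shows that the $i$th coordinate of $D_s(x)-D_{2s}(x)$ is $\int\nabla\varphi\cdot\nabla v$.

By monotonicity, $z\mapsto z+\nabla v(z)$ maps no point outside $B(x,3s)$ into $B(x,2s)$. Hence
$$
\int\varphi\,d\nu=\int_{B(x,3s)}\big(\varphi(z+\nabla v(z))-\varphi(z)\big)\,dz=\int\nabla\varphi\cdot\nabla v+O(m^2/s).
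$$
This gives (5.9).

*Step 2: one step of decay.* Let $\tau=(d+1)/(d+2)$. We claim that there are $\theta,\delta\in(0,1/2)$ and $r_0$, depending only on $d$, such that
$$
r\ge r_0\quad\text{and}\quad\max(M(r),r^{1/4})\le m\le\delta r\qquad\text{imply}\qquad M(\theta r)\le\theta^\tau m.\tag{5.10}
$$

Fix $K\ge2$. If $\delta$ is small and $r_0$ is large, then
$$
|p-D_{Km}(x)|\le m/K\qquad\text{for }x\in B_{r/2},\ p\in\partial v(x).
$$
Otherwise take a sequence of counterexamples with $r\to\infty$ and $m/r\to0$, and rescale around $x$ by $m$. The gradients are bounded by 1 on balls that exhaust $\mathbb R^d$. Since $|x|\le m^4$, (2.2) shows that the image measures converge to Lebesgue measure. By Lemma 2.1, every limit potential is affine. This contradicts (S).

Now sum (5.9) over $s=Km,2Km,\dots$, until a scale $s_1\in(r/16,r/8]$ is reached. By (2.2),
$$
|D_{Km}-D_{s_1}|\le C+Cm/K\quad\text{on }B_{r/2}.
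$$
On this ball, $D_{s_1}$ has Lipschitz constant at most $Cm/r$. Comparing a point of $B_{\theta r}$ with the origin, where $0\in\partial v(0)$, we obtain
$$
M(\theta r)\le C\theta m+Cm/K+C .
$$
Choose first $\theta$, then $K$, and then $\delta$ and $r_0$. This proves (5.10).

*Step 3: iteration.* Increase $r_0$ so that $r^{1/4}\le\delta r$ for $r\ge r_0$. Fix $r\ge r_0$, put $r_j=\theta^{-j}r$ for $j\ge 1$ and $r_j=r$ for $j=0$, and for $0\le j\le k$ let
$$
m_j=\max\big(r_j^{1/4},\ r_j^\tau M(r_k)/r_k^\tau\big).
$$
The growth assumption gives $M(r_k)/r_k^\tau\to0$. So for large $k$ we have $m_j\le\delta r_j$ for all $j\le k$. Downward induction using (5.10) gives $M(r_j)\le m_j$. Letting $k\to\infty$, we find that $M(r)\le r^{1/4}$.

By (5.9), it follows that $|D_s(0)-D_{2s}(0)|\le Cs^{-1/4}$ for $s\ge C$. Since $u$ is centered and $\nabla u$ grows sublinearly,
$$
D_s(0)=\eta_s*\nabla u(x_0)+x_0\to x_0 .
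$$
Therefore $|D_s(0)-x_0|\le Cs^{-1/4}$ for $s\ge C$. In particular, $|x_0|\le C$. Translating back gives $|\nabla u(x)|\le C(1+|x|)^{1/4}$. Finally, $\eta_s*\nabla u(0)$ differs from $D_s(0)-x_0$ by at most $Cs^{-3/4}$ for $s\ge1$. Hence $u\in\mathcal T_{A_0}$, with $A_0$ depending only on $d$. ∎
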